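\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\calC{\mathcal{C}}
\def\calH{\mathcal{H}}
\def\calL{\mathcal{L}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calX{\mathcal{X}}
\def\frg{\mathfrak{g}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{pp}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{cons}[subsubsection]{Construction}
\newtheorem{exam}[subsubsection]{Example}
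\numberwithin{equation}{section}

\title[Birational maps of hyperk\"ahler manifolds]{Dynamical degrees of birational maps\\ of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J42, 37F80; Secondary 14E07, 14C20}

\begin{document}

\begin{abstract}
Oguiso proved that the dynamical degrees of an automorphism of a hyperk\"ahler manifold of dimension $2n$ satisfy $\lambda_k=\lambda_1^k$ for $k\leq n$. We determine when this formula holds for a birational map. If $\lambda_1>1$, it holds in degree $k$ exactly when some iterate is an isomorphism in codimension $k$ on some hyperk\"ahler model. For every $n\geq2$ we construct birational maps for which it fails in all degrees $2\leq k\leq n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the growth of degrees under iteration of a birational self-map of a hyperk\"ahler manifold. Here ``hyperk\"ahler'' means projective and irreducible holomorphic symplectic.

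\subsection{Dynamical degrees: rational, regular and birational maps}

In this subsection, we review what is known and state the problem.

\subsubsection{Rational maps}
A dominant rational self-map $f$ of a projective manifold has dynamical degrees $\lambda_k(f)$. They measure the growth of the degrees of preimages of general subvarieties of codimension $k$. Dinh--Sibony (\cite{DS}) showed that they are birational invariants and that they bound the topological entropy. For a morphism they are the spectral radii on the groups $H^{k,k}$. In general they are hard to determine, especially for $2\leq k\leq\dim-2$, and even $\lambda_1$ of a birational map can be transcendental (\cite{BDJK}).

\subsubsection{Automorphisms of hyperk\"ahler manifolds}
Let $X$ be hyperk\"ahler of dimension $2n$. For an automorphism $f$ of $X$, Oguiso (\cite{Og09}) proved that
\begin{equation}\label{eq:Og}
\lambda_k(f)=\lambda_{2n-k}(f)=\lambda_1(f)^k,\qquad 0\leq k\leq n.
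\end{equation}
Thus all the dynamical degrees, and the entropy $n\log\lambda_1(f)$, can be read off from the action on $H^2(X)$.

\subsubsection{Birational maps of hyperk\"ahler manifolds}
Much of the theory extends to birational maps. Such a map $f$ acts functorially on $H^2(X)$, and $\lambda_1(f)$ is the spectral radius of this action. Lo Bianco (\cite{LB}) used this action to prove that $f$ is primitive when $\lambda_1(f)>1$. By work of Huybrechts (\cite{Hu}), the action on $H^2(X)$ even extends to an automorphism of the ring $H^*(X)$, whose spectral radius on $H^{2k}(X)$ is $\lambda_1(f)^k$ for $k\leq n$.

The problem we consider is whether (\ref{eq:Og}) holds for birational maps. Equivalently, are their dynamical degrees computed by this action on cohomology? To our knowledge this has been open in every dimension $2n\geq4$. We show that the answer is no, and we find exactly when the formula holds.

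\subsection{New features of the birational case}

Huybrechts' ring automorphism is induced by an effective correspondence which is the graph of $f$ over the domain of $f$, but has further components over the indeterminacy locus. The degrees of $f^m$ see only the graph. We have to decide whether the graph keeps a positive share of the total degree as $m\to\infty$.

We prove a zero-one law for this share. The graphs define a limiting linear functional on the cohomology of all blow-ups of $X$. Monotonicity and scaling force it to vanish on classes supported over the indeterminacy loci. It therefore cannot distinguish the correspondence from the graph, and so it is an eigenvector of the ring automorphism. This determines it up to a scalar $\rho$, and comparing $f$ with $f^{-1}$ gives $\rho^2=\rho$.

Working on all blow-ups at once is the method of Boucksom--Favre--Jonsson (\cite{BFJ}) and Dang--Favre (\cite{DF1}, \cite{DF2}). Our functional is a movable intersection product in the sense of \cite{BDPP}. Lesieutre (\cite{Le}) used the scaling of eigenclasses of a birational map of a Calabi--Yau threefold to show that different notions of numerical dimension disagree.

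\subsection{Main Results}

Let $f$ be a birational self-map of a hyperk\"ahler manifold $X$ of dimension $2n$, and put $\lambda=\lambda_1(f)$. Log-concavity gives $\lambda_k(f)\leq\lambda^k$, and (\ref{eq:Og}) is trivial when $\lambda=1$. We call a birational map of hyperk\"ahler manifolds an {\em isomorphism in codimension $k$} if its indeterminacy locus has codimension $>k$.

\begin{thm}[See Th. \ref{th:main}]
Suppose $\lambda>1$, and let $1\leq k\leq n$. Then $\lambda_k(f)=\lambda^k$ if and only if some iterate of $f$ is an isomorphism in codimension $k$ on some hyperk\"ahler manifold birational to $X$. In particular, (\ref{eq:Og}) holds for all $k$ if and only if some iterate of $f$ is an automorphism of such a manifold.
\end{thm}

\begin{thm}[See Th. \ref{th:ex}]
For every $n\geq2$ there is a manifold of $K3^{[n]}$-type with a birational self-map $f$ such that
\begin{equation*}
\lambda_k(f)<\lambda^{\min(k,2n-k)}\qquad\text{for all }2\leq k\leq 2n-2.
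\end{equation*}
The topological entropy of $f$ is strictly smaller than $n\log\lambda$.
\end{thm}

Both results rest on the following dichotomy for the movable self-intersections of the expanding eigenclass $D_+\in H^2(X,\RR)$.

\begin{pp}[See Prop. \ref{p:01} and Cor. \ref{c:nu}]
On a suitable hyperk\"ahler model, $\langle D_+^k\rangle$ equals either $D_+^k$ or $0$, for each $k\leq n$. The first case occurs exactly when $\lambda_k(f)=\lambda^k$.
\end{pp}

When $\lambda_k(f)<\lambda^k$ we do not compute $\lambda_k(f)$, and we do not decide whether it is algebraic.

Sec. \ref{s:not} fixes notation. Sec. \ref{s:mod} treats birational models, positive parts of movable classes, and the correspondence attached to $f$. In Sec. \ref{s:main} we prove the results above. App. \ref{s:app} contains the general positivity estimates that we use.

\section{Notations and conventions}\label{s:not}

\subsection{General notations}
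We work over $\CC$. Let $X$ be a projective manifold of dimension $d$, and let $N^1(X)$ be its real N\'eron--Severi space. We fix a very ample class $H$ and a K\"ahler form $\omega$ in this class. Put
\begin{equation*}
\calH^j=\varinjlim_Y H^{j,j}(Y,\RR),\qquad \calN=\varinjlim_Y N^1(Y)\subset\calH^1,
\end{equation*}
where $Y$ runs over the projective manifolds with a birational morphism to $X$, and the transition maps are pull-backs. Classes on $X$ are identified with their images in $\calH^*$. Cup product and $\int:\calH^d\to\RR$ are well defined, and so are nef and pseudo-effective classes in $\calN$. We write $M\leq M'$ if $M'-M$ is pseudo-effective. The push-forward of $M\in\calN$ to $X$ is denoted by $M_X$.

The indeterminacy locus of a birational map $\varphi$ is $\Ind(\varphi)$. Pull-back by $\varphi$ is an isomorphism $\varphi^\sharp$ between the rings $\calH^*$ of the target and the source. It is functorial and preserves $\int$, nefness and the order.

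For a birational self-map $f$, put $\deg_k(f)=\int(f^\sharp H)^kH^{d-k}$ and $\lambda_k(f)=\lim_m\deg_k(f^m)^{1/m}$. We use the following facts (\cite{DS}, \cite{Da}). There is a constant $C$ with $\deg_k(f^{a+b})\leq C\deg_k(f^a)\deg_k(f^b)$, so that
\begin{equation}\label{eq:sub}
\lambda_k(f)^m\leq C\deg_k(f^m)\qquad\text{for all }m\geq1.
\end{equation}
The $\lambda_k$ are invariant under birational conjugation, the sequence $\log\lambda_k(f)$ is concave, $\lambda_k(f^r)=\lambda_k(f)^r$ for $r\geq1$, and $\lambda_k(f^{-1})=\lambda_{d-k}(f)$.

\subsection{Notations concerning the manifold $X$}
From now on $X$ is hyperk\"ahler of dimension $d=2n$, with symplectic form $\sigma$ and Beauville--Bogomolov form $q$. We refer to \cite{Hu} and \cite{Ma11} for the basic theory. The Fujiki relation reads
\begin{equation}\label{eq:Fuj}
\int v^{2n}=c_X\,q(v)^n,\qquad v\in H^2(X,\CC),\quad c_X>0.
\end{equation}
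The {\em positive cone} is the component of $\{q>0\}\subset N^1(X)$ containing $H$. Its elements are big. Let $\calC$ be its intersection with the closed movable cone. For $1\leq k\leq n$ put
\begin{equation*}
\Omega_k=(\sigma\wedge\bar\sigma)^{n-k}.
\end{equation*}

A birational map $\varphi$ between hyperk\"ahler manifolds contracts no divisor, and it induces a Hodge isometry $\varphi^*$ on $H^2$. This is functorial, and compatible with $\varphi^\sharp$ and push-forward. A birational self-map multiplies $\sigma$ by a scalar of absolute value one, so it fixes the class of $\Omega_k$ in $\calH^*$.

\subsection{Notations concerning the map $f$}
We fix a birational self-map $f$ of $X$ with $\lambda=\lambda_1(f)>1$. An {\em iterate} of $f$ is a power $f^r$ with $r\geq1$. The isometry $f^*$ of the Lorentzian space $N^1(X)$ has spectral radius $\lambda$. Hence there are isotropic classes $D_\pm$ in the closure of the positive cone with
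\begin{equation*}
f^*D_\pm=\lambda^{\pm1}D_\pm,\qquad q(D_+,D_-)=1.
\end{equation*}
Their orthogonal complement in $N^1(X)$ is negative definite, so
\begin{equation}\label{eq:conv}
\lambda^{-m}f^{*m}v\longrightarrow q(v,D_-)D_+\qquad(v\in N^1(X),\ m\to\infty).
\end{equation}
Taking $v=H$, we see that $D_+$ lies in the closed movable cone, and likewise $D_-$. The {\em axis} of $f$ is the cone $\{aD_++bD_-:a,b>0\}\subset\calC$.

Comparing coefficients in (\ref{eq:Fuj}) gives, for $1\leq k\leq n$,
\begin{equation}\label{eq:kappa}
\kappa_k:=\int D_+^kD_-^k\Omega_k=\int D_\pm^k(D_++D_-)^k\Omega_k>0,
\end{equation}
and
\begin{equation}\label{eq:pos}
\int D_+^kH^k\Omega_k>0,\qquad \int D_+^kH^{2n-k}>0.
\end{equation}

\section{Birational models and correspondences}\label{s:mod}

In this section, we attach two objects to $f$: a monotone family of nef classes in $\calN$, and an automorphism of the cohomology ring of $X$.

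\subsection{Marked models}

A {\em marked model} is a birational map $\varphi:X\dashrightarrow X'$ to a hyperk\"ahler manifold, taken up to isomorphisms of $X'$. We identify $N^1(X')$ with $N^1(X)$ by $\varphi^*$. Viewing a class as a class on $X'$ and applying $\varphi^\sharp$ gives a linear map
\begin{equation*}
\iota_\varphi:N^1(X)\to\calN,\qquad\text{with }\iota_\varphi(v)_X=v.
\end{equation*}

The following is a known consequence of the existence and finiteness of log terminal models for big boundaries, together with Namikawa's theorem that these models are smooth.

\begin{prop}[\cite{BCHM}, \cite{Na}; see \cite{HT09}, \cite{MZ}]\label{p:cham}
Every class in $\calC$ is nef on some marked model, and it has a neighborhood which meets the nef cones of only finitely many marked models.
\end{prop}

\begin{defn}
A marked model is {\em adapted} to $f$ if its nef cone meets the axis of $f$.
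\end{defn}

Adapted models exist by Prop. \ref{p:cham}. If $X$ itself is adapted, then so are the marked models $f^m:X\dashrightarrow X$, because the axis is invariant.

\begin{lemma}\label{l:codim}
Among birational maps of hyperk\"ahler manifolds of dimension $2n$, the isomorphisms in codimension $k$ are closed under inversion and composition. An isomorphism in codimension $n$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $\varphi:X\dashrightarrow X'$ have domain $U$. It preserves the symplectic form up to a scalar, so it is \'etale on $U$, hence an open immersion. The manifolds $X$ and $X'$ have the same Betti numbers (\cite[Th. 4.6]{Hu}). So $X-U$ and $X'-\varphi(U)$ have the same virtual Poincar\'e polynomial, and therefore the same dimension. This gives the first assertion.

Let $D$ be the strict transform of an ample effective divisor on $X'$. Its stable base locus is $\Ind(\varphi)$. If this is nonempty, then $D$ is not nef, by the base point free theorem. The cone theorem for $(X,\epsilon D)$ gives a contraction of a $D$-negative ray, whose exceptional locus lies in $\Ind(\varphi)$. The exceptional locus of a projective birational contraction of a symplectic $2n$-fold has dimension at least $n$ (\cite{Wi}). So $\codim\Ind(\varphi)\leq n$.
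\end{proof}

\subsection{The positive part}

\begin{cons}
For $v\in\calC$, choose a marked model $\varphi$ on which $v$ is nef, and put $P(v)=\iota_\varphi(v)$. This is a nef class in $\calN$.
\end{cons}

\begin{lemma}\label{l:max}
Let $M\in\calN$ be nef and let $v\in\calC$. If $M_X\leq v$, then $M\leq P(v)$.
\end{lemma}
\begin{proof}
Represent $M$ on a manifold $Y$ dominating $X$ and $X'$. The negativity lemma for $Y\to X'$ gives $M\leq\iota_\varphi(M_X)$. The class $\iota_\varphi(v-M_X)$ is pseudo-effective.
\end{proof}

It follows that $P(v)$ does not depend on the chosen model. Moreover $P$ is monotone and homogeneous, and $P(f^*v)=f^\sharp P(v)$. For $x>0$ put
\begin{equation*}
A_x=P(D_-+xD_+),\qquad B_x=P(D_++xD_-).
\end{equation*}
Both families are nondecreasing in $x$, and
\begin{equation}\label{eq:scale}
f^\sharp A_x=\lambda^{-1}A_{\lambda^2x},\qquad f^\sharp B_x=\lambda B_{\lambda^{-2}x}.
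\end{equation}
Replacing $f$ by $f^{-1}$ exchanges the two families.

\subsection{The correspondence attached to $f$}

\begin{prop}[Huybrechts]\label{p:Z}
Let $U$ be the domain of $f$. There is an automorphism $Z^*$ of the graded ring $H^*(X,\RR)$, preserving $\int$ and the Hodge decomposition, such that
\begin{equation}\label{eq:graph}
(Z^*\beta)|_U=(f|_U)^*\beta\qquad\text{for all }\beta\in H^*(X,\RR).
\end{equation}
In particular $Z^*=f^*$ on $H^2(X,\RR)$.
\end{prop}
\begin{proof}
The proof of \cite[Th. 4.6]{Hu} gives two smooth proper families $\calX,\calX'$ over a disk, both with central fiber $X$, and a bimeromorphic map $F:\calX\dashrightarrow\calX'$. This map is an isomorphism over the punctured disk and induces $f$ on the central fiber. It is defined by the sections of a high power of a line bundle $\calL$ on $\calX$ extending $f^*H$, and these sections restrict to the complete linear system on $X$. That system has no base point in $U$, so $F$ is holomorphic along $U$.

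Let $Z\subset X\times X$ be the limit cycle of the graphs of the isomorphisms $F_t$. It acts on cohomology as $F_t^*$ does under parallel transport, hence by a ring automorphism preserving $\int$. It is algebraic, so it preserves Hodge types. Over $U$ it is the graph of $f$, which gives (\ref{eq:graph}). Finally, $H^2(X)\to H^2(U)$ is injective.
\end{proof}

\begin{lemma}\label{l:simple}
For $1\leq k\leq n$, the eigenvalue $\lambda^k$ of $Z^*$ on $H^{2k}(X,\CC)$ is simple, and all other eigenvalues have smaller absolute value.
\end{lemma}
\begin{proof}
By \cite{LL} and \cite{Ve}, the Lie algebra $\frg=\mathfrak{so}(H^2(X,\RR),q)$ acts on $H^*(X,\RR)$ by derivations of degree zero, extending its action on $H^2$ and preserving $\int$. Its complexification contains the operator $w$ which acts by $(a-b)/2$ on $H^{a,b}$. It is the semisimple part of the degree zero part of the algebra generated by all Lefschetz $\mathfrak{sl}_2$-triples. So it is normalized by $Z^*$.

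Let $h\in\frg$ act by $\pm1$ on $D_\pm$ and by zero on their orthogonal complement. It is conjugate to $w$ under $\mathrm{SO}(H^2(X,\CC))$. So $h$ is semisimple on $H^{2k}$, and its largest eigenvalue is $k$, of multiplicity $h^{2k,0}(X)=1$. It commutes with $w$ and $Z^*$, since it does so on $H^2$.

The operator $u=Z^*\exp(-h\log\lambda)$ is a real ring automorphism. It preserves $\int$ and Hodge types, and it fixes $G=D_++D_-$. The connected group with Lie algebra $\mathfrak{so}(H^{1,1}(X,\RR))$ acts by ring automorphisms preserving $\int$ and Hodge types, and it carries $G$ to a K\"ahler class. So the hard Lefschetz theorem and the Hodge--Riemann relations hold for $G$. Hence $u$ preserves a positive definite Hermitian form, and its eigenvalues have absolute value one. As $u$ commutes with $h$, the lemma follows.
\end{proof}

\section{The zero-one law and the dynamical degrees}\label{s:main}

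In this section, we prove the main results. In Sec. \ref{ss:T}--\ref{ss:01} we assume that $X$ is adapted, and we rescale $D_\pm$ so that $G=D_++D_-$ is nef on $X$. Thus $A_1=B_1=G$. We fix $1\leq k\leq n$ and write $\Omega=\Omega_k$.

\subsection{The limiting functionals}\label{ss:T}

The notions of weak and strong positivity of forms are recalled in Sec. \ref{ss:forms}.

\begin{lemma}\label{l:Omega}
There is $C>0$ such that, in the sense of weak positivity,
\begin{equation*}
0\leq\Omega\leq C\omega^{2n-2k},\qquad C^{-1}\omega^{2n-k}\leq\omega^k\wedge\Omega\leq C\omega^{2n-k}.
\end{equation*}
\end{lemma}
\begin{proof}
We have $\Omega=\eta\wedge\bar\eta$, where $\eta=\sigma^{n-k}$ is holomorphic of even degree. So $\Omega\geq0$. On a tangent subspace $V$ of codimension $k$, the form $\sigma$ has rank at least $2n-2k$. Thus $\eta|_V\neq0$, and $\omega^k\wedge\Omega$ is a strictly positive volume form on $V$. The constant exists by compactness of the Grassmann bundles of $X$.
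\end{proof}

\begin{cons}
For $\gamma\in\calH^k$ put
\begin{equation*}
T_-(\gamma)=\lim_{x\to0}\int A_x^k\,\gamma\,\Omega,\qquad T_+(\gamma)=\lim_{x\to0}\int B_x^k\,\gamma\,\Omega.
\end{equation*}
If $\gamma$ is the class of a closed strongly positive form, then these integrals are nonnegative and nondecreasing in $x$, by Lem. \ref{l:pos}. Such classes span $\calH^k$, so the limits exist.
\end{cons}

From (\ref{eq:scale}) we get
\begin{equation}\label{eq:Tinv}
T_-(f^\sharp\gamma)=\lambda^kT_-(\gamma).
\end{equation}
Let $\Delta\in\calN$ be pseudo-effective, and let $M_2,\dots,M_k$ be nef classes which are $\leq RH$. Lem. \ref{l:pos} and Lem. \ref{l:Omega} give
\begin{equation}\label{eq:Tbound}
0\leq T_-(\Delta M_2\cdots M_k)\leq C_R\|\Delta\|,
\end{equation}
where $\|\Delta\|$ is defined in Sec. \ref{ss:unif}, and $C_R$ does not depend on $\Delta$ or the $M_i$. Here we use that $A_x\leq G$ for $x\leq1$.

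\subsection{Vanishing over the indeterminacy locus}

In this subsection, we show that $T_-$ ignores the classes which distinguish a correspondence from the graph it contains.

\begin{prop}\label{p:linear}
Let $M_2,\dots,M_k\in\calN$ be nef, and put $M=M_2\cdots M_k$.
\begin{enumerate}
\item The number $\tau=T_-(B_xM)$ is independent of $x>0$.
\item For every adapted marked model $\varphi$ and every $v\in N^1(X)$,
\begin{equation*}
T_-(\iota_\varphi(v)M)=q(v,D_-)\,\tau.
\end{equation*}
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $x>x'$. For $m\geq1$ put $\epsilon=\lambda^{-2m}$ and $M_i^{(m)}=\lambda^{-m}(f^m)^\sharp M_i$. By (\ref{eq:scale}) and (\ref{eq:Tinv}),
\begin{equation*}
T_-\big((B_x-B_{x'})M\big)=T_-\big((B_{\epsilon x}-B_{\epsilon x'})M_2^{(m)}\cdots M_k^{(m)}\big).
\end{equation*}
The push-forwards of the nef classes $M_i^{(m)}$ to $X$ are bounded, by (\ref{eq:conv}). So Lem. \ref{l:max} gives $M_i^{(m)}\leq RH$, with $R$ independent of $m$. By (\ref{eq:Tbound}) the right side lies between $0$ and $C_R\|B_{\epsilon x}-B_{\epsilon x'}\|$. This tends to zero as $m\to\infty$, by Prop. \ref{p:unif}.

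(2) First let $v\in\calC$. Write $v=aD_++bD_-+z$, with $z$ orthogonal to $D_\pm$. Then $a=q(v,D_-)>0$, $b>0$, $q(z)\leq0$ and $2ab+q(z)>0$.

If $a'>a$, then $a'(D_++xD_-)-v$ lies in the positive cone for large $x$. Hence $P(v)\leq a'B_x$. If $0<a'<a+q(z)/2b$, then $v-a'(D_++xD_-)$ lies in the positive cone for small $x$. Hence $P(v)\geq a'B_x$. By (1) and (\ref{eq:Tbound}) we obtain
\begin{equation}\label{eq:sand}
\big|T_-(P(v)M)-a\tau\big|\leq\frac{|q(z)|}{2b}\,\tau.
\end{equation}

Now consider the linear form $\ell(v)=T_-(\iota_\varphi(v)M)-q(v,D_-)\tau$. Let $G'$ be a class on the axis which is nef on the model $\varphi$, and let $H'$ be ample on this model. By (1), $\ell(G')=0$. For $s>0$ we have $P(G'+sH')=\iota_\varphi(G'+sH')$, and the component $z$ of $G'+sH'$ is $O(s)$. So (\ref{eq:sand}) gives $s|\ell(H')|=O(s^2)$ as $s\to0$. Thus $\ell(H')=0$, and the ample classes span $N^1(X)$.
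\end{proof}

For $m\geq1$ let $U_m$ be the domain of $f^m$. Choose birational morphisms $p,p':Y\to X$ with $p'=f^m\circ p$, such that $Y$ is a projective manifold, $p$ is an isomorphism over $U_m$, and $E=Y-p^{-1}(U_m)$ is a simple normal crossings divisor.

\begin{cor}\label{c:van}
If $\gamma\in H^{k,k}(Y,\RR)$ restricts to zero on $Y-E$, then $T_-(\gamma)=0$.
\end{cor}
\begin{proof}
Put $v=f^{*m}H$. The linear system defining $f^m$ has class $v$ and base locus $\Ind(f^m)$. So
\begin{equation*}
N=p^*v-p'^*H=\iota_{\mathrm{id}}(v)-\iota_{f^m}(v)
\end{equation*}
is the class of an effective divisor whose support is all of $E$. Let $\omega_Y$ be a K\"ahler form in an ample class on $Y$. Both marked models are adapted, so $T_-(N\omega_Y^{k-1})=0$ by Prop. \ref{p:linear}. By (\ref{eq:Tbound}) it follows that
\begin{equation}\label{eq:Ei}
T_-(E_i\,\omega_Y^{k-1})=0
\end{equation}
for every component $e_i:E_i\hookrightarrow Y$ of $E$.

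We claim that $T_-(e_{i*}\psi)\geq0$ for each closed strongly positive $(k-1,k-1)$-form $\psi$ on $E_i$. Represent $A_x$ on a blow-up $\pi:Y'\to Y$ such that $\pi^*E_i=\sum_jm_jE'_j$ has smooth components. Each $E'_j$ maps to $E_i$. Writing $e_{i*}\psi$ as a product with the Thom class of $E_i$, we find
\begin{equation*}
\int A_x^k\,(e_{i*}\psi)\,\Omega=\sum_jm_j\int_{E'_j}A_x^k\,\pi^*\psi\,\Omega.
\end{equation*}
This is nonnegative by Lem. \ref{l:pos}, which proves the claim.

If $\psi$ is any closed real $(k-1,k-1)$-form on $E_i$, then $C\omega_Y^{k-1}\pm\psi$ are strongly positive for large $C$. The claim and (\ref{eq:Ei}) give $T_-(e_{i*}\psi)=0$. Finally, $\gamma$ is a sum of classes $e_{i*}\psi$, by \cite[Cor. 8.2.8]{De}.
\end{proof}

\subsection{The zero-one law}\label{ss:01}

\begin{prop}\label{p:01}
There is $\rho_k\in\{0,1\}$ such that
\begin{equation*}
T_\pm(\beta)=\rho_k\int D_\pm^k\,\beta\,\Omega\qquad\text{for all }\beta\in H^{k,k}(X,\RR).
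\end{equation*}
\end{prop}
\begin{proof}
Take $m=1$ in Cor. \ref{c:van}. By (\ref{eq:graph}), the class $p^*Z^*\beta-p'^*\beta$ vanishes on $Y-E$. Therefore
\begin{equation*}
T_-(Z^*\beta)=T_-(f^\sharp\beta)=\lambda^kT_-(\beta).
\end{equation*}
The linear form $\beta\mapsto\int D_-^k\beta\,\Omega$ satisfies the same equation, and it is nonzero by (\ref{eq:kappa}). By Lem. \ref{l:simple}, the restriction of $T_-$ to $H^{k,k}(X,\RR)$ is a multiple $\rho_-$ of this form. The same argument for $f^{-1}$ gives a constant $\rho_+$ for $T_+$.

Now take any $m$, and put $\epsilon=\lambda^{-2m}$. The class $B_\epsilon=\lambda^{-m}p'^*G$ lives on $Y$, and $B_\epsilon^k-p^*p_*B_\epsilon^k$ vanishes on $Y-E$. By (\ref{eq:kappa}), (\ref{eq:Tinv}) and Cor. \ref{c:van},
\begin{equation*}
\rho_-\kappa_k=T_-(G^k)=T_-(B_\epsilon^k)=T_-(p_*B_\epsilon^k)=\rho_-\int B_\epsilon^k\,D_-^k\,\Omega.
\end{equation*}
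As $m\to\infty$, the last term tends to $\rho_-T_+(D_-^k)=\rho_-\rho_+\kappa_k$. So $\rho_-=\rho_-\rho_+$. By symmetry $\rho_+=\rho_-\rho_+$. Hence $\rho_-=\rho_+\in\{0,1\}$.
\end{proof}

\begin{lemma}\label{l:deg}
We have $\lambda_k(f)=\lambda^k$ if $\rho_k=1$, and $\lambda_k(f)<\lambda^k$ if $\rho_k=0$.
\end{lemma}
\begin{proof}
Since $G$ is big, $R^{-1}G\leq H\leq RG$ for some $R$. Applying $(f^m)^\sharp$ gives
\begin{equation*}
R^{-1}B_\epsilon\leq\lambda^{-m}(f^m)^\sharp H\leq RB_\epsilon,\qquad\epsilon=\lambda^{-2m}.
\end{equation*}
By Lem. \ref{l:pos} and Lem. \ref{l:Omega}, the number $\lambda^{-km}\deg_k(f^m)$ is bounded above and below by fixed positive multiples of $\int B_\epsilon^kH^k\Omega$. This integral tends to $\rho_k\int D_+^kH^k\Omega$.

If $\rho_k=1$, the limit is positive by (\ref{eq:pos}), so $\lambda_k(f)=\lambda^k$. If $\rho_k=0$, then $(\lambda_k(f)/\lambda^k)^m\to0$ by (\ref{eq:sub}).
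\end{proof}

We next translate the condition $\rho_k=1$ into geometry. The set $D_++\Amp(X)$ is open and contained in $\calC$. Call one of its elements {\em good} if it is rational and is ample on some marked model. Good classes are dense in $D_++\Amp(X)$, by Prop. \ref{p:cham}.

\begin{lemma}\label{l:base}
Suppose $\lambda_k(f)=\lambda^k$. If a good class is ample on the marked model $\varphi$, then $\varphi$ is an isomorphism in codimension $k$.
\end{lemma}
\begin{proof}
Let $u$ be good, with model $\varphi_u$. For sufficiently divisible $r$, the base locus of $|ru|$ on $X$ is $\Ind(\varphi_u)$. Let $c$ be the least codimension of these loci, and suppose $c\leq k$. By log-concavity $\lambda_c(f)=\lambda^c$, so $\rho_c=1$ by Lem. \ref{l:deg}.

Choose a good $u_0$ and a component $S$ of $\Ind(\varphi_{u_0})$ of codimension $c$. For good $u$, let $\ord_S(u)$ be the multiplicity along $S$ of a general member of $|ru|$, divided by $r$. It is independent of the sufficiently divisible integer $r$, and $a=\ord_S(u_0)>0$. If $u$ is good and close to $D_+$, then $u_0-u$ is ample, and so $\ord_S(u)\geq a$.

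By the choice of $c$, any $c$ general members of $|ru|$ meet properly. The part of their intersection outside the base locus has as its class the push-forward of $r^cP(u)^c$. The rest is an effective cycle, which contains $S$ with multiplicity at least $(ra)^c$ (\cite[Sec. 12.4]{Fu}). By Lem. \ref{l:Omega},
\begin{equation}\label{eq:defect}
\int\big(u^c-P(u)^c\big)H^c\,\Omega_c\geq a^c\int_SH^c\,\Omega_c>0.
\end{equation}

On the other hand $u-D_+$ is ample, so $P(u)\geq B_x$ for small $x$. Since $\rho_c=1$, Lem. \ref{l:pos} and Prop. \ref{p:01} give
\begin{equation*}
\int P(u)^cH^c\,\Omega_c\geq\int D_+^cH^c\,\Omega_c.
\end{equation*}
Letting $u\to D_+$ contradicts (\ref{eq:defect}).
\end{proof}

Recall that the movable product $\langle D^j\rangle$ of a pseudo-effective class is the limit of $\langle(D+\epsilon H)^j\rangle$ as $\epsilon\to0$. The numerical dimension $\nu(D)$ is the largest $j$ with $\langle D^j\rangle\neq0$ (\cite{BDPP}).

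\begin{cor}\label{c:nu}
On an adapted model, $\langle D_+^k\rangle=\rho_kD_+^k$ for $k\leq n$, and $\nu(D_+)$ is the largest $k\leq n$ with $\lambda_k(f)=\lambda^k$. On the other hand, $\vol(D_++\epsilon H)$ always has order $\epsilon^n$.
\end{cor}
\begin{proof}
By Lem. \ref{l:max}, for $v\in\calC$ the product $\langle v^j\rangle$ is the push-forward of $P(v)^j$. Given $\epsilon>0$, we have $D_++xD_-\leq D_++\epsilon H$ for small $x$. Given $x,\delta>0$, we have $D_++\epsilon H\leq(1+\delta)(D_++xD_-)$ for small $\epsilon$. So $\langle D_+^k\rangle$ is the limit of the push-forwards of $B_x^k$. Multiplication by $\Omega$ is an isomorphism $H^{k,k}\to H^{2n-k,2n-k}$, because $\sigma^{n-k}$ identifies the sheaves of holomorphic $k$-forms and $(2n-k)$-forms. Hence Prop. \ref{p:01} gives $\langle D_+^k\rangle=\rho_kD_+^k$.

Next, $\vol(D_++\epsilon H)=c_Xq(D_++\epsilon H)^n$ has order $\epsilon^n$. Since $P(D_++\epsilon H)+\epsilon H\leq P(D_++2\epsilon H)$, we get
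\begin{equation*}
\epsilon^{2n-j}\int P(D_++\epsilon H)^jH^{2n-j}=O(\epsilon^n).
\end{equation*}
Thus $\langle D_+^j\rangle=0$ for $j>n$. We conclude by Lem. \ref{l:deg}.
\end{proof}

\subsection{The criterion}

We no longer assume that $X$ is adapted.

\begin{theorem}\label{th:main}
Let $f$ be a birational self-map of a hyperk\"ahler manifold $X$ of dimension $2n$, with $\lambda=\lambda_1(f)>1$. For $1\leq k\leq n$, the following are equivalent:
\begin{enumerate}
\item $\lambda_k(f)=\lambda^k$;
\item $\lambda_{2n-k}(f)=\lambda^k$;
\item on some marked model, some iterate of $f$ is an isomorphism in codimension $k$;
\item on every adapted model, some iterate of $f$ is an isomorphism in codimension $k$.
\end{enumerate}
If they fail, then both degrees in (1) and (2) are smaller than $\lambda^k$. For $k=n$, the iterates in (3) and (4) are automorphisms.
\end{theorem}
\begin{proof}
(1)$\Rightarrow$(4). We may assume that the given adapted model is $X$, and that $G=D_++D_-$ is nef. For $m\geq1$, the class
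\begin{equation*}
f^{*m}G=(\lambda^m-\lambda^{-m})D_++\lambda^{-m}G
\end{equation*}
is a positive multiple of a limit of good classes. By the local finiteness in Prop. \ref{p:cham}, there is a marked model $\varphi_m$ on which $f^{*m}G$ is nef and some good class is ample. By Lem. \ref{l:base}, $\varphi_m$ is an isomorphism in codimension $k$.

The class $G$ is nef on each marked model $\varphi_m\circ f^{-m}$, and there are only finitely many such models. So there are $m<m'$ and an isomorphism $\psi$ with $\varphi_{m'}f^{-m'}=\psi\varphi_mf^{-m}$. Then
\begin{equation*}
f^{m'-m}=\varphi_m^{-1}\psi^{-1}\varphi_{m'}
\end{equation*}
is an isomorphism in codimension $k$, by Lem. \ref{l:codim}.

(4)$\Rightarrow$(3) holds because adapted models exist.

(3)$\Rightarrow$(1). We may assume that $g=f^r$ is an isomorphism in codimension $k$ on $X$. Then so is each $g^m$. The intersection of $k$ general members of the linear system defining $g^m$ has no component in $\Ind(g^m)$, for dimension reasons. Hence
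\begin{equation*}
\deg_k(g^m)=\int(g^{*m}H)^kH^{2n-k}.
\end{equation*}
By (\ref{eq:conv}) and (\ref{eq:pos}) this has order $\lambda^{rmk}$.

Condition (3) is the same for $f$ and $f^{-1}$, and $\lambda_1(f^{-1})=\lambda$. This gives (2)$\Leftrightarrow$(3). The last two assertions follow from log-concavity and Lem. \ref{l:codim}.
\end{proof}

\subsection{Examples}

\begin{exam}
Suppose $X$ has Picard number two. Then the axis is the whole positive cone, so $X$ is adapted. If $X$ has finite automorphism group, Th. \ref{th:main} gives $\lambda_n(f)<\lambda^n$. This applies to the variety of lines on a very general cubic fourfold containing a cubic scroll. Hassett--Tschinkel (\cite{HT10}) showed that it has a birational self-map of infinite order, while its nef cone has rational boundary rays.
\end{exam}

\begin{theorem}\label{th:ex}
For each $n\geq2$ there are a hyperk\"ahler manifold $X$ of $K3^{[n]}$-type and a birational self-map $f$ with $\lambda=\lambda_1(f)>1$, such that $\lambda_k(f)<\lambda^{\min(k,2n-k)}$ for $2\leq k\leq2n-2$. The entropy of $f$ is smaller than $n\log\lambda$. Moreover $\nu(D_+)=1$, although $\vol(D_++\epsilon H)$ has order $\epsilon^n$.
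\end{theorem}
\begin{proof}
Put $N=(2n-2)(4n-3)$. By surjectivity of the period map there is a K3 surface $S$ with $\Pic(S)=\ZZ C\oplus\ZZ w$, where $C$ is a smooth rational curve, $C\cdot w=0$ and $w^2=2N$. Write $H^2(S^{[n]},\ZZ)=H^2(S,\ZZ)\oplus\ZZ e$, where $2e$ is the class of the exceptional divisor and $q(e)=2-2n$.

Take a line in $C^{[2]}\cong\PP^2$, and add $n-2$ distinct fixed points of $S-C$. This gives a smooth rational curve $R\subset S^{[n]}$. We have $R\cdot v=C\cdot v$ for $v\in H^2(S)$, and $R\cdot e=1$. So
\begin{equation*}
R\cdot v=\frac{q(\delta,v)}{2n-2},\qquad\text{where }\delta=(2n-2)C-e,\quad q(\delta)=-N.
\end{equation*}
The plane $C^{[2]}$ is Lagrangian in $S^{[2]}$. Hence the normal bundle of $R$ is the sum of $\calO^{2n-4}$ and an extension of $\calO(-1)\oplus\calO(-2)$ by $\calO(1)$. Its space of sections has dimension $2n-2$. Moving the line and the points gives a family of this dimension. So the Hilbert scheme is smooth of dimension $2n-2$ at $R$, and the deformations of $R$ sweep out a subvariety of codimension two.

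The lattice $L=\ZZ w\oplus\ZZ\delta$ is primitive, and
\begin{equation*}
q(xw+y\delta)=N(2x^2-y^2).
\end{equation*}
Let $X$ be a very general small deformation of $S^{[n]}$ on which $L$ stays of type $(1,1)$. Then $\Pic(X)=L$, and $X$ is projective by the criterion of \cite{Hu}.

A rational curve whose deformation space has dimension $2n-2$ deforms over the whole locus where its class stays of Hodge type (\cite{Ra}, \cite[Sec. 4]{AV}). Since the fiber is smooth at $R$, the relative Douady space is smooth over that locus at $R$. The rank of the evaluation map is lower semicontinuous. So the deformations of $R$ in $X$ sweep out a subset of codimension at most two.

On a manifold of $K3^{[n]}$-type, a prime divisor of negative square is a multiple of a class of square $-2$ or $2-2n$ (\cite{Ma13}). All squares in $L$ are multiples of $N>2n-2$, so $X$ has no such divisor. Hence the closed movable cone is the closure of the positive cone (\cite[Sec. 6]{Ma11}), and its boundary rays are irrational. By \cite[Th. 1.5]{Og14}, the group of birational self-maps of $X$ is then infinite. It acts on $L$ with finite kernel, so it contains a map $f$ with $\lambda>1$. As the Picard number is two, $X$ is adapted.

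The class $w$ lies in the positive cone up to sign and is orthogonal to $\delta$. So $D_+\cdot R$ and $D_-\cdot R$ have opposite signs. Replacing $f$ by its inverse if necessary, assume $D_+\cdot R<0$. By (\ref{eq:conv}), $(f^{*m}H)\cdot R<0$ for all large $m$. Thus $\Ind(f^m)$ contains all deformations of $R$ for all large $m$. By Lem. \ref{l:codim}, no iterate of $f$ is an isomorphism in codimension two on $X$.

Condition (4) of Th. \ref{th:main} therefore fails for all $2\leq k\leq n$, which gives the inequalities. The entropy is at most $\max_k\log\lambda_k(f)$ by \cite{DS}. The last assertion is Cor. \ref{c:nu}.
\end{proof}

\appendix

\section{Generalities on products of nef classes}\label{s:app}

In this appendix, $X$ is any projective manifold of dimension $d\geq2$.

\subsection{Positive forms}\label{ss:forms}
We follow \cite[Ch. III, Sec. 1]{Dem}. A real $(j,j)$-form is {\em weakly positive} if it restricts to a nonnegative volume form on every tangent subspace of dimension $j$. It is {\em strongly positive} if at each point it is a sum of products of semipositive $(1,1)$-forms. Both properties are preserved by holomorphic pull-back. The product of a strongly positive form and a weakly positive form is weakly positive. For any smooth real $(j,j)$-form $\psi$, the form $C\omega^j+\psi$ is strongly positive when $C$ is large.

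\begin{lemma}\label{l:pos}
Let $\psi$ be a closed weakly positive $(d-j,d-j)$-form on a projective manifold mapping birationally to $X$. If $\Delta\in\calN$ is pseudo-effective and $M_2,\dots,M_j\in\calN$ are nef, then $\int\Delta M_2\cdots M_j\psi\geq0$. In particular, $\int M_1\cdots M_j\psi$ is nonnegative and is monotone in each nef class $M_i$.
\end{lemma}
\begin{proof}
Represent everything on one manifold. By continuity and linearity we may assume that $\Delta$ is a prime divisor and that the $M_i$ are K\"ahler. The integrand is then a nonnegative volume form on $\Delta$.
\end{proof}

\subsection{A uniform estimate}\label{ss:unif}
For pseudo-effective $\Delta\in\calN$, put
\begin{equation*}
\|\Delta\|=\sup\Big\{\int\Delta M_2\cdots M_d\ :\ M_i\in\calN\text{ nef},\ M_i\leq H\Big\}.
\end{equation*}
The following statement is proved by iterating the Cauchy--Schwarz inequality, a standard device in pluripotential theory. See \cite{DF2} for closely related results on nef b-divisors.

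\begin{prop}\label{p:unif}
Let $(B_x)_{0<x\leq1}$ be a nondecreasing family of nef classes in $\calN$. Then $\|B_x-B_{x'}\|\to0$ as $x\to0$, uniformly in $x'\leq x$.
\end{prop}
\begin{proof}
After scaling, assume $B_1\leq H$. Put $V=B_{x'}$ and $\Delta=B_x-V$. Let $\Theta$ be a product of $d-2$ nef classes which are $\leq H$, and write $(\alpha,\beta)=\int\alpha\beta\Theta$. Put $h=(H,H)$, so that $0\leq h\leq\int H^d$. We claim that for every nef $M\leq H$,
\begin{equation}\label{eq:CS}
(\Delta,M)\leq2(\Delta,H)+\sqrt{h\,(\Delta,V)}.
\end{equation}
If $h=0$, this follows from $(\Delta,M)\leq(B_x,M)\leq h$. Suppose $h>0$. By the Hodge index theorem the form is negative semidefinite on $H^\perp$. Let $\Delta'$ and $M'$ be the projections to $H^\perp$, and put $b=(M,H)/h\in[0,1]$. Then
\begin{equation*}
(\Delta,M)=b(\Delta,H)+(\Delta',M'),\qquad -(M',M')=b^2h-(M,M)\leq h.
\end{equation*}
Since $-(\Delta,\Delta)=(\Delta,V)-(\Delta,B_x)\leq(\Delta,V)$, we also have
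\begin{equation*}
-(\Delta',\Delta')\leq(\Delta,H)^2/h+(\Delta,V).
\end{equation*}
The Cauchy--Schwarz inequality now gives (\ref{eq:CS}).

Let $s_j$ be the supremum of $\int\Delta M_2\cdots M_d$, where $j$ of the $M_i$ are arbitrary nef classes $\leq H$ and each of the others is $H$ or $V$. Then $s_{d-1}=\|\Delta\|$, and (\ref{eq:CS}) gives
\begin{equation*}
s_j\leq2s_{j-1}+\Big(s_{j-1}\int H^d\Big)^{1/2}.
\end{equation*}
So it suffices to show that $s_0\to0$. For $0\leq i\leq d-1$,
\begin{equation*}
\int\Delta V^iH^{d-1-i}\leq\int B_x^{i+1}H^{d-1-i}-\int B_{x'}^{i+1}H^{d-1-i}.
\end{equation*}
The function $x\mapsto\int B_x^{i+1}H^{d-1-i}$ is nonnegative and nondecreasing, so it has a limit at $0$. Hence the right side tends to zero, uniformly in $x'\leq x$.
\end{proof}

\end{document}
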